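\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bl}{\bar{\lambda}}
\newcommand{\bs}{\bar{\sigma}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hersch's inequality on surfaces of any topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hersch's inequality with its optimal constant on every closed surface and for every index $k$. The harmonic mean of the area-normalized Laplace eigenvalues $\bar\lambda_k,\bar\lambda_{k+1},\bar\lambda_{k+2}$ never exceeds the supremum of $\bar\lambda_k$ over all metrics, and equality holds exactly at the maximizers of $\bar\lambda_k$. This identifies the minimizers of the Yang--Yau functional in every genus. On the torus, for instance, $\bar\lambda_1^{-1}+\bar\lambda_2^{-1}+\bar\lambda_3^{-1}\geq 3\sqrt3/(8\pi^2)$, with equality only for the flat equilateral metric. We also obtain the optimal Hersch--Payne--Schiffer inequality for two consecutive Steklov eigenvalues on every compact surface with boundary.

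The proof uses no explicit test functions. It rests on a bound for the distribution of the energy of a minimal surface among the axes of an ellipsoid, applied to almost minimizing metrics.
\end{abstract}

\maketitle

The theorem of Hersch \cite{hersch} is usually quoted as a bound on the first Laplace eigenvalue of the sphere, but it is a statement about three eigenvalues. For a metric $h$ on a closed connected surface $\Sigma$, let $0=\lambda_0(h)<\lambda_1(h)\leq\lambda_2(h)\leq\cdots$ be the spectrum of the Laplacian, and set
$$\bl_k(h)=\lambda_k(h)\,\mathrm{Area}(\Sigma,h),\qquad \Lambda_k(\Sigma)=\sup_h\bl_k(h).$$
These suprema are finite \cite{korevaar,hassannezhad}. Hersch proved that every metric on $\mathbb{S}^2$ satisfies
\begin{equation}\label{eq:hersch}
\frac1{\bl_1}+\frac1{\bl_2}+\frac1{\bl_3}\geq\frac{3}{8\pi},
\end{equation}
and $\Lambda_1(\mathbb S^2)=8\pi$ follows. Berger \cite{berger} took up the corresponding questions on the torus, where he found that the flat equilateral metric does not minimize the sum of the first six reciprocals. Yang and Yau \cite{yangyau} extended \eqref{eq:hersch} to orientable surfaces, with $8\pi$ replaced by $8\pi d$ if the conformal class carries a meromorphic function of degree $d$.

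Much has been learnt since about the single eigenvalue $\bl_1$. Its supremum is known on the projective plane \cite{liyau}, on the torus \cite{nadirashvili,ckm}, on the Klein bottle \cite{jnp,egj,ckm} and in genus two \cite{ns}. It is attained on every closed surface \cite{petridesgso,kps}. The bound of Yang and Yau for $\bl_1$ is not sharp except in genus zero and two \cite{karpukhinyy}, and it has been improved in \cite{ros,kv}.

Less is known about the left-hand side of \eqref{eq:hersch}. Petrides \cite{petridesgso} proved that it has a minimizer on every orientable surface, and that the minimizer comes from a branched minimal immersion into an ellipsoid. This leaves open the value of the minimum and the shape of the ellipsoid. To our knowledge the value was known only on the sphere, on the projective plane \cite{wz2} and in genus two. The ellipsoid need not be round for similar functionals: it is not for $\bl_1^{-1}+t\bl_2^{-1}$ on $\mathbb S^2$ when $t$ is large \cite{petridesnp}.

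\subsection*{Main results}

Maximal metrics may have conical singularities, so we allow them. A metric is \emph{admissible} if it has the form $Vg$, where $g$ is a smooth metric and $V\geq0$ is a smooth function with finitely many zeros. The supremum of $\bl_k$ over admissible metrics is again $\Lambda_k(\Sigma)$.

\begin{theo}\label{theo:hersch}
Let $\Sigma$ be a closed connected surface, orientable or not, and let $k\geq1$. Every admissible metric on $\Sigma$ satisfies
$$\frac1{\bl_k}+\frac1{\bl_{k+1}}+\frac1{\bl_{k+2}}\geq\frac3{\Lambda_k(\Sigma)},$$
with equality if and only if $\bl_k=\Lambda_k(\Sigma)$.
\end{theo}

The constant is optimal, because the left-hand side is at most $3/\bl_k$. For $k=1$, the theorem says that on every closed surface the minimizers of the Yang--Yau functional are exactly the maximizers of $\bl_1$. We deduce it from a stronger inequality.

\begin{theo}\label{theo:main}
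Under the same assumptions,
\begin{equation}\label{eq:main}
\frac1{\bl_k\bl_{k+1}}+\frac1{\bl_k\bl_{k+2}}+\frac1{\bl_{k+1}\bl_{k+2}}\geq\frac3{\Lambda_k(\Sigma)^2},
\end{equation}
with equality if and only if $\bl_k=\Lambda_k(\Sigma)$. In particular $\bl_k\bl_{k+1}\leq\Lambda_k(\Sigma)^2$.
\end{theo}

Indeed, if $u_0,u_1,u_2$ denote the three reciprocals, \eqref{eq:main} can be written
\begin{equation}\label{eq:remainder}
(u_0+u_1+u_2)^2\geq\frac9{\Lambda_k(\Sigma)^2}+\frac12\sum_{i<j}(u_i-u_j)^2 .
\end{equation}
This is Theorem \ref{theo:hersch} with a remainder that is the same for all $\Sigma$ and $k$.

Every value of $\Lambda_k(\Sigma)$, and every upper bound for it, now gives an inequality for three eigenvalues. The values in \cite{nadirashvili,jnp,egj,ckm} give the following.

\begin{cor}
Every admissible metric on the torus satisfies
$$\frac1{\bl_1}+\frac1{\bl_2}+\frac1{\bl_3}\geq\frac{3\sqrt3}{8\pi^2},$$
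with equality only for the flat equilateral metrics. On the Klein bottle the optimal constant is $1/\big(4\pi\,\mathrm E(2\sqrt2/3)\big)$, where $\mathrm E$ is the complete elliptic integral of the second kind.
\end{cor}

The constant of Yang and Yau on the torus is $3/(16\pi)$. For higher eigenvalues one may insert $\Lambda_k(\mathbb S^2)=8\pi k$ \cite{knpp}, $\Lambda_k(\mathbb{RP}^2)=4\pi(2k+1)$ \cite{karpukhinrp2}, or the value $\Lambda_2(\mathbb T^2)=8\pi+8\pi^2/\sqrt3$ from the recent preprint \cite{pigazzini}.

\medskip

Now let $\Sigma$ be a compact connected surface with non-empty boundary. Let $\bs_k$ be the $k$-th non-zero Steklov eigenvalue multiplied by the length of $\partial\Sigma$, and let $\sigma_k^*(\Sigma)<\infty$ be its supremum over smooth metrics \cite{hassannezhad}. On the disk, Hersch, Payne and Schiffer \cite{hps} proved that $\bs_k\bs_{k+1}\leq(2\pi k)^2$, and $2\pi k=\sigma_k^*$ by \cite{gp1}. Extensions to other orientable surfaces, with explicit constants, were given in \cite{gp2,karpukhinsteklov}. We obtain the optimal constant in every topology.

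\begin{theo}\label{theo:steklov}
For every compact connected surface $\Sigma$ with non-empty boundary and every $k\geq1$,
$$\sup_h\ \bs_k(h)\,\bs_{k+1}(h)=\sigma_k^*(\Sigma)^2 .$$
\end{theo}

With the values of $\sigma_1^*$ found by Fraser and Schoen \cite{fraserschoen} (see also the appendix of \cite{petridessteklov}), this gives $\bs_1\bs_2\leq12\pi^2$ on the M\"obius band. On the annulus it gives $\bs_1\bs_2\leq16\pi^2/T_0^2$, where $T_0>0$ solves $T_0=\coth T_0$.

\subsection*{Overview of earlier approaches and of the proof}

The known lower bounds for reciprocal sums transplant the coordinates of a sphere by a conformal map \cite{hersch,yangyau,chen,eddaoudi}. The closest results to ours are those of Wang and Zeng. In \cite{wz1} they add quadratic remainders to \eqref{eq:hersch} on $\mathbb S^2$. In \cite{wz2} they bound the left-hand side of \eqref{eq:hersch} from below by $3/(2\mathcal W)$, where $\mathcal W$ is the infimum of the Willmore energy of conformal immersions into spheres. This is sharp in the conformal class of a minimal immersion by first eigenfunctions. It does not give the optimal constant on the torus, since $\liminf\mathcal W\geq8\pi$ when the conformal class degenerates \cite{kuwertli}.

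We vary the metric instead. Suppose that the left-hand side of \eqref{eq:main} has a smooth minimizer of unit area, with eigenvalues $a\leq b<c$. By the Euler--Lagrange equation of \cite{petridesell,pt}, eigenfunctions then define a conformal minimal map $x$ of total energy $1$ into an ellipsoid. The coordinates with eigenvalue $c$ carry the energy
$$\frac{a+b}{2(a+b+c)}.$$
The tangent plane of $x$ and the normal to the ellipsoid span three dimensions, so they cannot fit into the two coordinates with eigenvalues $a$ and $b$. We make this quantitative in Lemma \ref{lem:pointwise}, and it shows that the energy in question is strictly larger than the value above. The case $a<b=c$ is excluded in the same way. Hence $a=b=c$, which proves \eqref{eq:main}. A related use of the projection onto the tangent plane and the normal, for immersions into round spheres, appears in \cite{wz2}.

Minimizers need not exist when $k\geq2$, so we apply this argument to almost minimizers. From Petrides \cite{petridesvar,petridesgso} we take the use of Ekeland's principle on the space of continuous metrics, which produces almost conformal maps by eigenfunctions. We also penalize the density of the area measure. These maps then solve a Ginzburg--Landau system (compare \cite{ks}), and a clearing-out argument as in \cite{bbh} keeps them uniformly close to the ellipsoid. Only integral identities are needed afterwards. We never take a limit of the maps, so bubbling and degeneration of the conformal class play no role.

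\subsection*{Side remarks and open questions}

Our theorems identify the optimal constants with $\Lambda_k(\Sigma)$ and $\sigma_k^*(\Sigma)$. They do not compute these numbers where they are unknown.

Three terms cannot be replaced by four in general, as the round sphere shows. We do not know whether the flat equilateral torus minimizes the sum of the first four reciprocals among all tori. The square torus does so in its conformal class \cite{wz2}.

The proof varies the conformal structure. It therefore leaves open whether Theorem \ref{theo:hersch} holds with $\Lambda_k(\Sigma)$ replaced by the supremum of $\bl_k$ in the conformal class of the metric.

\subsection*{Organization of the paper}

Section \ref{sec:framework} sets up the variational problem and associates a map by eigenfunctions to every almost minimizer. Section \ref{sec:laplace} proves Theorems \ref{theo:hersch} and \ref{theo:main}. Section \ref{sec:steklov} proves Theorem \ref{theo:steklov}, and needs only Section \ref{sec:framework}.

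\section{Variational framework}\label{sec:framework}

Throughout this section $\Sigma$ is a compact connected surface and $g_0$ is a smooth metric on $\Sigma$. Integrals over $\Sigma$ are taken with respect to its area measure $dA_0$. The boundary is empty in the Laplace case and non-empty in the Steklov case.

\subsection{Continuous metrics with a fixed area measure}

Let $\cG$ be the set of continuous metrics on $\Sigma$ whose area measure is $dA_0$. It is complete for the distance
$$d(g,g')=\max_{v\in T\Sigma,\ v\neq0}\left|\log\frac{g'(v,v)}{g(v,v)}\right| .$$
For $g\in\cG$ and $u\in H^1(\Sigma)$ we write $D_g(u)=\int_\Sigma|\nabla u|_g^2$. Then
\begin{equation}\label{eq:compare}
e^{-d(g,g')}D_g\leq D_{g'}\leq e^{d(g,g')}D_g .
\end{equation}

Let $H$ be a continuous field of trace-free $g$-symmetric endomorphisms of $T\Sigma$, and let $\|H\|$ be the maximum of its operator norm. The metrics $g_t=g(e^{-tH}\cdot,\cdot)$ belong to $\cG$, and
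\begin{equation}\label{eq:path}
d(g,g_t)=|t|\,\|H\|,\qquad D_{g_t}(u)=\int_\Sigma g(e^{tH}\nabla u,\nabla u).
\end{equation}

\subsection{Generalized eigenvalues}

In the Laplace case we set
$$\cV=\Big\{V\in L^2(\Sigma)\ ;\ V\geq0,\ \int_\Sigma V=1\Big\},\qquad B(u)=B_V(u)=\int_\Sigma Vu^2 .$$
In the Steklov case $B(u)$ is the mean value of $u^2$ on $(\partial\Sigma,g_0)$. It stays fixed, and the variable $V$ is to be ignored.

In both cases $B$ is a non-negative compact quadratic form of infinite rank on $H^1(\Sigma)$. We use the same letters for quadratic forms and their bilinear forms. Since $B(1)=1$, the form $D_g+B$ defines a norm equivalent to that of $H^1$. The problem $D_g(\varphi,\cdot)=\lambda B(\varphi,\cdot)$ therefore has a discrete spectrum
$$0=\lambda_0(g,V)<\lambda_1(g,V)\leq\lambda_2(g,V)\leq\cdots\to+\infty,$$
given by the min-max formula for $D_g/B$.

\begin{prop}\label{prop:continuity}
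Let $j\geq1$.
\begin{enumerate}
\item The function $\log\lambda_j(\cdot,V)$ is $1$-Lipschitz on $\cG$.
\item If $V_n\to V$ weakly in $L^2$, with $V_n,V\in\cV$, then $\lambda_j(g,V_n)\to\lambda_j(g,V)$.
\item For every $(g,V)$ there are smooth metrics $h_n$ whose normalized Laplace (resp.\ Steklov) eigenvalues converge to those of $(g,V)$. In particular $\lambda_j(g,V)$ is at most $\Lambda_j(\Sigma)$ (resp.\ $\sigma_j^*(\Sigma)$).
\end{enumerate}
\end{prop}

\begin{proof}
Item (1) follows from \eqref{eq:compare}.

For (2), the embedding $H^1\subset L^4$ is compact. The products $uv$ of elements of the unit ball of $H^1$ thus form a relatively compact subset of $L^2$. Hence $B_{V_n}\to B_V$ in norm, as forms on $H^1$. It remains to note that $(1+\lambda_j)^{-1}$ is a max-min value of $B/(D_g+B)$.

For (3), approximate $g$ by smooth elements of $\cG$, and $V$ by smooth positive elements of $\cV$. For smooth data, $\lambda_j(g,V)=\bl_j(Vg)$ by conformal invariance of the Dirichlet integral. In the Steklov case, choose a metric conformal to $g$ whose length measure on $\partial\Sigma$ is that of $g_0$.
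\end{proof}

Conversely, every admissible metric of unit area on a closed surface can be written $Vg$, with $g\in\cG$ and $V\in\cV$ smooth. So a continuous function of finitely many eigenvalues has the same infimum over smooth metrics, over admissible metrics and over $\cG\times\cV$. In particular, the last infimum does not depend on $g_0$.

\subsection{First variation}

Fix $(g,V)$, integers $k,\ell\geq1$, and $B$-orthonormal eigenfunctions $\varphi_j$ for the eigenvalues $\lambda_j=\lambda_j(g,V)$. We set
$$E=\mathrm{span}\{\varphi_j\ ;\ j\geq k,\ \lambda_j\leq\lambda_{k+\ell-1}\}.$$
This space is finite dimensional. It excludes $\varphi_{k-1}$ even if $\lambda_{k-1}=\lambda_k$. A \emph{frame} is a $B$-orthonormal family $(\psi_0,\dots,\psi_{\ell-1})$ in $E$ such that $\psi_i$ is an eigenfunction for $\lambda_{k+i}$.

\begin{prop}\label{prop:derivative}
Let $g_t$ be as in \eqref{eq:path}, let $V'\in\cV$, and set $V_t=V+t(V'-V)$. Each $\lambda_j(g_t,V_t)$ has a right derivative $\dot\lambda_j$ at $t=0$, and there is a frame such that
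$$\dot\lambda_{k+i}\geq\int_\Sigma g(H\nabla\psi_i,\nabla\psi_i)-\lambda_{k+i}\int_\Sigma(V'-V)\psi_i^2,\qquad0\leq i<\ell.$$
\end{prop}

\begin{proof}
The forms $D_{g_t}$ and $B_{V_t}$ on $H^1$ are analytic in $t$, and their sum is positive definite for small $|t|$. We apply analytic perturbation theory \cite[Chapter VII]{kato} to the compact form $B_{V_t}$ relative to this sum. If $\lambda=\lambda_p=\cdots=\lambda_q$ lists a full eigenvalue, then $\dot\lambda_p\leq\cdots\leq\dot\lambda_q$ are the eigenvalues, relative to $B$, of the form
$$\psi\mapsto\int_\Sigma g(H\nabla\psi,\nabla\psi)-\lambda\int_\Sigma(V'-V)\psi^2$$
on the eigenspace of $\lambda$.

Suppose that this eigenspace meets $E$ non-trivially. Restrict the form to the intersection, and take its eigenvectors there in increasing order. If $p\geq k$, the intersection is the whole eigenspace and we obtain equalities. If $p<k$, it has codimension $k-p$. By Cauchy's interlacing theorem, the $(i+1)$-th eigenvalue of the restriction is then at most $\dot\lambda_{k+i}$.
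\end{proof}

\subsection{Maps associated to almost minimizers}

Let $F$ be a $\mathcal C^1$ function on $(0,\infty)^\ell$ such that the numbers
$$w_i=-t_i\,\partial_iF(t_0,\dots,t_{\ell-1})$$
are positive and have sum $1$. We set
$$f(g,V)=F(\lambda_k,\dots,\lambda_{k+\ell-1}),\qquad J_\eps(g,V)=f(g,V)+\frac\eps2\int_\Sigma V^2,$$
where $\eps\geq0$, and $\eps=0$ in the Steklov case. By Proposition \ref{prop:continuity}, $f$ is $1$-Lipschitz in $g$. Below, the $w_i$ are evaluated at the eigenvalues of the pair under consideration.

The next statement is a variant of the approximate Euler--Lagrange equation of \cite{petridesgso}. The separation argument behind it goes back to \cite{nadirashvili,fraserschoen}.

\begin{prop}\label{prop:map}
Let $\delta\geq0$, and assume that $(g,V)$ satisfies
\begin{equation}\label{eq:almostmin}
J_\eps(g',V')\geq J_\eps(g,V)-\delta\,d(g,g')\qquad\text{for all }(g',V').
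\end{equation}
Let $N=\dim E$. Let $L$ be the diagonal $N\times N$ matrix whose entries are the eigenvalues of the $\varphi_j$ that span $E$, and let $P_\lambda$ be the projection of $\R^N$ onto $\ker(L-\lambda)$. There is a map $z\in H^1(\Sigma,\R^N)$ with the following properties, where $x=L^{-1/2}z$.
\begin{enumerate}
\item Each coordinate satisfies $D_g(z_\alpha,\cdot)=L_{\alpha\alpha}B(z_\alpha,\cdot)$. For each eigenvalue $\lambda$ of $L$,
$$\int_\Sigma|\nabla P_\lambda x|_g^2=B(P_\lambda z)=\sum_{i\,;\,\lambda_{k+i}=\lambda}w_i .$$
\item The eigenvalues $\mu_1\geq\mu_2\geq0$ of $\sum_\alpha dx_\alpha\otimes dx_\alpha$ with respect to $g$ satisfy
$$\int_\Sigma(\mu_1+\mu_2)=1,\qquad\int_\Sigma(\mu_1-\mu_2)\leq\delta .$$
\item In the Laplace case, set $\kappa=1+\eps\int_\Sigma V^2$. Then $|z|^2+\eps V\geq\kappa$ almost everywhere, with equality almost everywhere on $\{V>0\}$.
\end{enumerate}
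\end{prop}

\begin{proof}
\textbf{Step 1: One tensor for all variations.}
Let $K$ be the convex hull of the tensors $\sum_iw_i\,\psi_i\otimes\psi_i$, as $(\psi_i)$ ranges over the frames. It is a compact convex subset of $E\otimes E$. Each $R\in K$ is symmetric, non-negative and block diagonal with respect to the eigenspaces. We can therefore write $R=\sum_\alpha z_\alpha\otimes z_\alpha$, where the $z_\alpha$ are multiples of the vectors of a $B$-orthonormal basis of $E$ made of eigenfunctions. The trace of $R$ on each block is the sum of the corresponding $w_i$. Thus the map $z=(z_\alpha)$ satisfies (1), and so the first identity of (2).

The function $|z|^2$ and the tensor $\sum_\alpha dx_\alpha\otimes dx_\alpha$ depend only on $R$, and linearly. Set
$$\Psi(R;H,V')=\int_\Sigma(V'-V)\big(|z|^2+\eps V\big)-\int_\Sigma\sum_\alpha g(H\nabla x_\alpha,\nabla x_\alpha)+\delta\|H\| .$$
Apply \eqref{eq:almostmin} to $(g_t,V_t)$ and let $t\downarrow0$. The right derivative of $f$ is $-\sum_iw_i\dot\lambda_{k+i}/\lambda_{k+i}$, so Proposition \ref{prop:derivative} gives
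$$\max_{R\in K}\Psi(R;H,V')\geq0\qquad\text{for all }(H,V').$$
The function $\Psi$ is affine and continuous in $R$, and convex in $(H,V')$. By the minimax theorem \cite{fan}, a single $R\in K$ satisfies $\Psi(R;H,V')\geq0$ for all $(H,V')$. We fix the map $z$ associated to this $R$.

\medskip
\noindent\textbf{Step 2: Conclusion.}
Take $V'=V$. At each point, the maximum of $\sum_\alpha g(H\nabla x_\alpha,\nabla x_\alpha)$ over trace-free symmetric $H$ of norm at most $1$ is $\mu_1-\mu_2$. A measurable maximizing field is an almost everywhere limit of continuous fields of norm at most $1$. This gives the inequality in (2).

Take $H=0$. Then
$$\int_\Sigma V'(|z|^2+\eps V)\geq\int_\Sigma V(|z|^2+\eps V)=\kappa\qquad\text{for all }V'\in\cV.$$
Normalized indicator functions show that $|z|^2+\eps V\geq\kappa$ almost everywhere. Since $\int_\Sigma V(|z|^2+\eps V-\kappa)=0$, equality holds almost everywhere on $\{V>0\}$.
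\end{proof}

\section{Laplace spectral functionals}\label{sec:laplace}

In this section $\Sigma$ is closed, $k$ is fixed and $\ell=3$. We write $a\leq b\leq c$ for $\lambda_k,\lambda_{k+1},\lambda_{k+2}$. For $\theta\geq0$ we use the function
$$F_\theta(a,b,c)=\frac1{2+\theta}\log\left(\frac{a+b+c}{3\,abc\,a^{\theta}}\right)$$
and the associated functional $f_\theta$. Note that $(a+b+c)/(abc)$ is the left-hand side of \eqref{eq:main}, and that $F_\theta(a,a,a)=-\log a$. With $s=a+b+c$, the weights are
\begin{equation}\label{eq:weights}
w_0=\frac{b+c+\theta s}{(2+\theta)s},\qquad w_1=\frac{a+c}{(2+\theta)s},\qquad w_2=\frac{a+b}{(2+\theta)s}.
\end{equation}
They are positive and have sum $1$. The parameter $\theta$ provides a margin that absorbs the error terms.

\subsection{Choice of the minimizing sequence}

Fix $\theta>0$, and let $m$ be the infimum of $f_\theta$ over smooth metrics. It is finite, because $F_\theta$ decreases in each variable and $c\leq\Lambda_{k+2}(\Sigma)$.

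For $0<\delta\leq1/2$, choose a smooth metric $g_0$ of unit area with $f_\theta(g_0,1)\leq m+\delta^2/2$. Then choose $0<\eps\leq\delta^2$ so small that, in normal coordinates on every $g_0$-ball of radius $\sqrt\eps$, the eigenvalues of $g_0$ lie in $[1/2,2]$. We apply Section \ref{sec:framework} with this metric $g_0$.

By Proposition \ref{prop:continuity} and weak compactness in $L^2$, the minimum
$$G(g)=\min_{V\in\cV}J_\eps(g,V)$$
is attained for every $g\in\cG$. The function $G$ is $1$-Lipschitz, $G\geq m$, and $G(g_0)\leq m+\delta^2$. Ekeland's principle \cite{ekeland} gives $g\in\cG$ such that
$$d(g,g_0)\leq\delta,\qquad G(g)\leq G(g_0),\qquad G(g')\geq G(g)-\delta\,d(g,g')\ \text{ for all }g'\in\cG.$$
Let $V$ realize $G(g)$. Then $(g,V)$ satisfies \eqref{eq:almostmin}. Since $f_\theta\geq m$, we also have
\begin{equation}\label{eq:small}
f_\theta(g,V)\leq m+\delta^2,\qquad\eps\int_\Sigma V^2\leq2\delta^2 .
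\end{equation}
The first inequality, together with $(a+b+c)/(abc)\geq1/(ac)$, shows that
\begin{equation}\label{eq:bounds}
0<a_0\leq a\leq b\leq c\leq\Lambda_{k+2}(\Sigma),
\end{equation}
where $a_0$ does not depend on $\delta$.

Let $z,x,L,\kappa,\mu_1,\mu_2$ be given by Proposition \ref{prop:map}. We have $1\leq\kappa\leq1+2\delta^2$ and
\begin{equation}\label{eq:GL}
\Delta_gz=V\,Lz\ \text{ weakly},\qquad\eps V=(\kappa-|z|^2)_+ ,
\end{equation}
where $\Delta_g\geq0$. From now on gradients are taken with respect to $g$, and $o(1)$ refers to $\delta\to0$. Constants depend only on $\Sigma$, $k$ and $\theta$. In particular they depend neither on $g_0$ nor on $N$.

\subsection{Convergence of $|z|$ to $1$}

Since $VLz\in L^{4/3}$, the map $z$ is continuous by the De Giorgi--Moser estimate \cite[Theorem 8.24]{gt}. For $\chi\in H^1\cap L^\infty$ we may therefore test \eqref{eq:GL} against $\chi z$, which gives
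\begin{equation}\label{eq:tested}
\int_\Sigma\chi\,V\langle Lz,z\rangle=\int_\Sigma\chi\,|\nabla z|^2+\frac12\int_\Sigma\langle\nabla\chi,\nabla|z|^2\rangle .
\end{equation}
Taking $\chi=1$, we see that $\int_\Sigma|\nabla z|^2\leq c$.

\begin{cl}\label{cl:ellipsoid}
As $\delta\to0$, we have $\max_\Sigma\big||z|^2-1\big|=o(1)$ and $\int_\Sigma\big|\nabla|z|^2\big|^2=o(1)$.
\end{cl}

\begin{proof}
\textbf{Step 1: $|z|^2\leq\kappa$.}
Take $\chi=(|z|^2-\kappa)_+$ in \eqref{eq:tested}. The left-hand side vanishes by \eqref{eq:GL}, so $\nabla\chi=0$. The constant $\chi$ vanishes where $V>0$, hence everywhere.

Set $\zeta=\kappa-|z|^2=\eps V$. Then $0\leq\zeta\leq2$, and \eqref{eq:small} gives
\begin{equation}\label{eq:potential}
\int_\Sigma\zeta^2\leq2\eps\delta^2 .
\end{equation}

\medskip
\noindent\textbf{Step 2: $\max\zeta=o(1)$.}
For a unit vector $\xi\in\R^N$, the scalar function $u=\langle z,\xi\rangle$ satisfies $|u|\leq\sqrt2$ and $|\Delta_gu|\leq C/\eps$. Consider a $g_0$-ball of radius $\sqrt\eps$ with center $p$. In normal coordinates, $\Delta_g$ is a divergence form operator with universal ellipticity constants, because $d(g,g_0)\leq1$. We rescale the ball to unit size, apply \cite[Theorem 8.24]{gt}, and take the supremum over $\xi$. This gives $C$ and $\beta>0$ such that
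$$|z(q)-z(p)|\leq C\left(\frac{\mathrm{dist}_{g_0}(p,q)}{\sqrt\eps}\right)^\beta\qquad\text{if }\mathrm{dist}_{g_0}(p,q)\leq\frac{\sqrt\eps}2 .$$
The same estimate holds for $\zeta$, with a larger $C$.

Suppose that $\zeta(p)=\max\zeta=2\eta$. Then $\zeta\geq\eta$ on the ball of center $p$ and radius $\sqrt\eps\,\min\{1/2,(\eta/C)^{1/\beta}\}$. By \eqref{eq:potential},
$$\eta^2\min\{1/2,(\eta/C)^{1/\beta}\}^2\leq C'\delta^2 .$$
Hence $\eta=o(1)$. Since $\kappa\to1$, this proves the first assertion.

\medskip
\noindent\textbf{Step 3: The gradient.}
Take $\chi=\zeta$ in \eqref{eq:tested}. The left-hand side is non-negative, so
$$\frac12\int_\Sigma|\nabla\zeta|^2\leq\int_\Sigma\zeta\,|\nabla z|^2\leq c\,\max\zeta=o(1).\qedhere$$
\end{proof}

\subsection{Distribution of the energy among the axes}

We take $\delta$ so small that $|z|\geq1/2$. Since $|z|^2=\langle Lx,x\rangle$, the unit normal to the ellipsoid through $x$ is
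$$n=\frac{Lx}{|Lx|}=\frac{L^{1/2}z}{|L^{1/2}z|}.$$
At almost every point, choose a $g$-orthonormal basis $(e_1,e_2)$ and define the symmetric $N\times N$ matrix
$$S=\sum_{i=1}^2dx(e_i)\,dx(e_i)^T .$$
It is non-negative and has rank at most two. Its two largest eigenvalues are $\mu_1$ and $\mu_2$, and
$$\tr(LS)=|\nabla z|^2,\qquad\tr(P_\lambda S)=|\nabla P_\lambda x|^2,\qquad\langle Sn,n\rangle=\frac{\big|\nabla|z|^2\big|^2}{4\langle Lz,z\rangle}.$$
We set $r=\sqrt{\mu_2\langle Sn,n\rangle}$. By Proposition \ref{prop:map}, Claim \ref{cl:ellipsoid}, \eqref{eq:bounds} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:errors}
\int_\Sigma\mu_2=\frac12+o(1),\qquad\int_\Sigma(\mu_1-\mu_2)=o(1),\qquad\int_\Sigma r=o(1).
\end{equation}

\begin{cl}\label{cl:share}
For each eigenvalue $\lambda$ of $L$, the energy $\mathcal E_\lambda=\int_\Sigma\tr(P_\lambda S)$ satisfies
$$\int_\Sigma\tr(LS)\,|P_\lambda n|^2=\lambda\,\mathcal E_\lambda+o(1).$$
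\end{cl}

\begin{proof}
Take $\chi=|P_\lambda n|^2=\lambda|P_\lambda z|^2/\langle Lz,z\rangle$ in \eqref{eq:tested}. The left-hand side is $\lambda\int_\Sigma V|P_\lambda z|^2$, which equals $\lambda\mathcal E_\lambda$ by Proposition \ref{prop:map}. Moreover
$$|\nabla\chi|\leq2|\nabla n|\leq4\sqrt{c/a}\,|\nabla z| .$$
The last term of \eqref{eq:tested} is therefore $o(1)$, by Claim \ref{cl:ellipsoid}.
\end{proof}

We now compare the integrand of Claim \ref{cl:share} with $\tr(P_\lambda S)$ at each point.

\begin{lem}\label{lem:pointwise}
Let $N\geq3$. Let $S\geq0$ be a symmetric $N\times N$ matrix of rank at most two, with largest eigenvalues $\mu_1\geq\mu_2$. Let $n$ be a unit vector and set $r=\sqrt{\mu_2\langle Sn,n\rangle}$.
\begin{enumerate}
\item If $L=\mathrm{diag}(a,b,c,\dots,c)$ with $0<a\leq b<c$, then
$$\tr(LS)\,|P_cn|^2+(a+b)\tr(P_cS)\geq(a+b)(\mu_2-2r).$$
\item If $L=\mathrm{diag}(a,c,\dots,c)$ with $0<a<c$, then
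$$\tr(LS)\,|P_an|^2+2c\,\tr(P_aS)\leq2c\,\big(\mu_2+r+2(\mu_1-\mu_2)\big).$$
\end{enumerate}
If $\mu_1=\mu_2$ and $r=0$, equality implies $\tr(P_cS)|P_cn|^2=0$ in the first case, and $\tr(P_aS)|P_an|^2=0$ in the second.
\end{lem}

\begin{proof}
Write $S=\mu_2\Pi+S'$, where $\Pi$ is an orthogonal projection of rank two, $S'\geq0$ and $\tr S'=\mu_1-\mu_2$. Then $\mu_2|\Pi n|\leq r$. The sum of the two projections $\Pi$ and $nn^T$ has norm $1+|\Pi n|$. Hence the vectors $\xi_\alpha$ of the standard basis satisfy
\begin{equation}\label{eq:twoproj}
|\Pi\xi_\alpha|^2+\langle n,\xi_\alpha\rangle^2\leq1+|\Pi n| .
\end{equation}

\medskip
\noindent\textbf{Case 1.}
Let $p=\tr(P_c\Pi)$, so that $|\Pi\xi_1|^2+|\Pi\xi_2|^2=2-p$. Summing \eqref{eq:twoproj} over $\alpha=1,2$ gives
$$p+|P_cn|^2\geq1-2|\Pi n| .$$
Since $|\Pi\xi_1|^2\leq1$, we also have
$$\tr(L\Pi)=cp+b(2-p)-(b-a)|\Pi\xi_1|^2\geq a+b+(c-b)p .$$
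As $S\geq\mu_2\Pi$, these two inequalities yield
$$\tr(LS)\,|P_cn|^2+(a+b)\tr(P_cS)\geq(a+b)(\mu_2-2r)+(c-b)\,\mu_2p\,|P_cn|^2 .$$
If $\mu_1=\mu_2$, then $\mu_2p=\tr(P_cS)$, which gives the statement on equality.

\medskip
\noindent\textbf{Case 2.}
We have
$$\tr(LS)\leq2c\mu_1-(c-a)\tr(P_aS),\qquad\tr(P_aS)\leq\mu_2|\Pi\xi_1|^2+\mu_1-\mu_2 .$$
By the second inequality and \eqref{eq:twoproj} with $\alpha=1$,
$$\mu_1|P_an|^2+\tr(P_aS)\leq\mu_2\big(1+|\Pi n|\big)+2(\mu_1-\mu_2).$$
Therefore
$$\tr(LS)\,|P_an|^2+2c\,\tr(P_aS)\leq2c\,\big(\mu_2+r+2(\mu_1-\mu_2)\big)-(c-a)\tr(P_aS)\,|P_an|^2 .\qedhere$$
\end{proof}

\subsection{Conclusion}

\begin{cl}\label{cl:round}
If $\delta$ is small enough, then $a=b=c$.
\end{cl}

\begin{proof}
Suppose first that $b<c$. By the definition of $E$, the matrix $L$ is $\mathrm{diag}(a,b,c,\dots,c)$, and $\mathcal E_c=w_2$. We integrate the first inequality of Lemma \ref{lem:pointwise}, using Claim \ref{cl:share} and \eqref{eq:errors}:
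$$(a+b+c)\,w_2\geq\frac{a+b}2-o(1).$$
By \eqref{eq:weights} the left-hand side is $(a+b)/(2+\theta)$. Since $\theta>0$ is fixed and $a+b\geq2a_0$, this is impossible for small $\delta$.

Suppose next that $a<b=c$. Then $L=\mathrm{diag}(a,c,\dots,c)$ and $\mathcal E_a=w_0$. The second inequality of Lemma \ref{lem:pointwise} gives
$$(a+2c)\,w_0\leq c+o(1).$$
By \eqref{eq:weights} the left-hand side is $c+\theta(a+c)/(2+\theta)$. This is again impossible for small $\delta$.
\end{proof}

By Claim \ref{cl:round}, \eqref{eq:small} and Proposition \ref{prop:continuity},
$$m+\delta^2\geq f_\theta(g,V)=-\log a\geq-\log\Lambda_k(\Sigma)$$
for all small $\delta$. Hence $m\geq-\log\Lambda_k(\Sigma)$. In other words, the eigenvalues of every admissible metric of unit area satisfy
$$\frac{a+b+c}{3\,abc\,a^\theta}\geq\Lambda_k(\Sigma)^{-2-\theta}.$$
Letting $\theta\to0$, we obtain \eqref{eq:main}. Each term on its left-hand side is at most $1/(\bl_k\bl_{k+1})$, so $\bl_k\bl_{k+1}\leq\Lambda_k(\Sigma)^2$.

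\subsection{The equality case}

If $\bl_k=\Lambda_k(\Sigma)$, the left-hand side of \eqref{eq:main} is at most $3/\Lambda_k(\Sigma)^2$, so equality holds.

Conversely, suppose that an admissible metric $Vg$ of unit area gives equality, and take $g_0=g$. By \eqref{eq:main} and Proposition \ref{prop:continuity}, the pair $(g,V)$ minimizes $f_0$ on $\cG\times\cV$. Proposition \ref{prop:map} then applies with $\eps=\delta=0$. The map $z$ is smooth by elliptic regularity, $\mu_1=\mu_2$, and $|z|=1$ on the dense set $\{V>0\}$. Thus $|z|\equiv1$ and $r\equiv0$. It follows that \eqref{eq:errors} and Claim \ref{cl:share} hold without error terms.

Assume that $a<c$. We set $P=P_c$ if $b<c$, and $P=P_a$ if $b=c$. For $\theta=0$, \eqref{eq:weights} gives
$$(a+b+c)\,w_2=\frac{a+b}2\ \text{ in the first case},\qquad(a+2c)\,w_0=c\ \text{ in the second}.$$
So the two sides of the relevant inequality of Lemma \ref{lem:pointwise} have the same integral, and they agree everywhere. By the last statement of the lemma,
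$$|\nabla Px|^2\,|Px|^2\equiv0 .$$
Then $|Px|^2$ is constant. Whether or not this constant is zero, we get $\nabla Px\equiv0$. This contradicts the fact that the energy of $Px$ is $w_2>0$ or $w_0>0$.

Hence $a=b=c$, and equality in \eqref{eq:main} reads $\bl_k=\Lambda_k(\Sigma)$. Theorem \ref{theo:main} is proved.

The inequality of Theorem \ref{theo:hersch} follows from \eqref{eq:remainder}. Equality there forces $u_0=u_1=u_2=1/\Lambda_k(\Sigma)$. Conversely, if $\bl_k=\Lambda_k(\Sigma)$, the sum of the reciprocals is at most $3/\Lambda_k(\Sigma)$, so equality holds. \qed

\section{Steklov spectral functionals}\label{sec:steklov}

For two eigenvalues it is enough to vary the conformal structure. The measure on the boundary stays fixed, and no penalization is needed.

\subsection{Choice of the almost minimizer}

Let $g_0$ be any smooth metric on a compact connected surface $\Sigma$ with non-empty boundary. We use the Steklov case of Section \ref{sec:framework} with $\ell=2$, so that $\lambda_j(g_0)=\bs_j(g_0)$. For $\theta>0$ we set
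$$f(g)=-\frac{(1+\theta)\log\lambda_k(g)+\log\lambda_{k+1}(g)}{2+\theta},\qquad w_0=\frac{1+\theta}{2+\theta},\qquad w_1=\frac1{2+\theta}.$$
By Proposition \ref{prop:continuity}, $f$ is Lipschitz and bounded from below on $\cG$. Fix $0<\delta<\theta/(2+\theta)$. Ekeland's principle gives $g\in\cG$ that satisfies $f(g)\leq f(g_0)$ and \eqref{eq:almostmin}. Let $x$ be the map of Proposition \ref{prop:map}.

\subsection{Conclusion}

Suppose that $\lambda_k(g)<\lambda_{k+1}(g)$. Then $x$ has exactly one coordinate $x_1$ with eigenvalue $\lambda_k(g)$, and its energy is $w_0$. Since $|\nabla x_1|_g^2\leq\mu_1$, we obtain
$$\frac{1+\theta}{2+\theta}=\int_\Sigma|\nabla x_1|_g^2\leq\int_\Sigma\mu_1\leq\frac{1+\delta}2 .$$
This contradicts the choice of $\delta$. Hence $\lambda_k(g)=\lambda_{k+1}(g)$, and
$$f(g_0)\geq f(g)=-\log\lambda_k(g)\geq-\log\sigma_k^*(\Sigma).$$
Letting $\theta\to0$ gives $\bs_k(g_0)\,\bs_{k+1}(g_0)\leq\sigma_k^*(\Sigma)^2$. The reverse inequality for the supremum follows from $\bs_k\bs_{k+1}\geq\bs_k^2$. Theorem \ref{theo:steklov} is proved. \qed

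\end{document}
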